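\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\E}{{\bf E}}
\newcommand{\im}{{\rm Im}\,}
\newcommand{\tr}{{\rm tr}\,}
\newcommand{\st}[1]{\bigskip\noindent{\bf #1}.\quad}
\newcommand{\pf}{\medskip\noindent{\it Proof}\qquad}
\newcommand{\ep}{\hfill$\Box$\bigskip}

\begin{document}

\title{Anderson transition and quantum diffusion\\ in $p$--adic spectral analysis}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The ultrametric ensemble is the random operator whose independent
Gaussian matrix elements have the kernel of the Vladimirov operator
$D^\alpha$ as their variance. Its spectral type is found for all
$\alpha>0$, at all energies and for any strength of the diagonal
disorder. The spectrum is purely absolutely continuous for $\alpha<1$,
purely singular continuous for $\alpha=1$, and pure point for
$\alpha>1$. At $\alpha=1$ the mean information dimension of the
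spectral measure lies strictly between 0 and 1. For $\alpha<1$ the
averaged Schr\"odinger evolution, computed in the basis of $p$--adic
wavelets, converges at large scales to the diffusion generated by
$D^\alpha$, with a rate proportional to the density of states.
\end{abstract}

\section{Introduction}

In this paper we find when a quantum particle with random hopping can
propagate in $p$--adic space, and how it propagates. Kozyrev
\cite{Koz} showed that the Vladimirov operator $D^\alpha$ has an
orthonormal basis of eigenfunctions supported on discs, the $p$--adic
wavelets. A potential does not produce extended states: on the lattice
$Q_p/Z_p$ the operator $D^\alpha+V$ never has absolutely continuous
spectrum \cite{SW2}, and for random $V$ with a regular distribution
its spectrum is pure point \cite{Kri}, \cite{SW1}.

We consider the operator $H$ whose matrix elements are random, with
the kernel of $D^\alpha$ as their variance. We prove that almost
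surely the spectrum of $H$ is
\begin{itemize}
\item purely absolutely continuous for $0<\alpha<1$ (Theorem 3);
\item purely singular continuous, with a fractal spectral measure, for
$\alpha=1$ (Theorem 5);
\item pure point for $\alpha>1$ (Theorem 6).
\end{itemize}
For $\alpha<1$ we also derive the $p$--adic diffusion equation, which
is used to model relaxation in disordered systems \cite{ABK}, from the
Schr\"odinger equation for $H$ (Theorem 8).

This model was introduced by Fyodorov, Ossipov and Rodriguez
\cite{FOR} as a hierarchical version of power--law random hopping
\cite{Lev}, \cite{MF}. They predicted an Anderson transition at
$\alpha=1$, with multifractal states at the critical point. The
closest rigorous results are due to von Soosten and Warzel. They
proved localization for all $\alpha>1$ in \cite{SW3}, so Theorem 6 is
essentially theirs, and we include a short proof for completeness. In
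\cite{SW4} they proved, for sufficiently small $\alpha$, H\"older
continuity of the spectral measures and delocalization in finite
volume. As far as we know, absolute continuity was not established for
any $\alpha$, and the spectral type at the critical point was unknown.
For the Anderson model on ${\bf Z}^d$, $d\ge3$, absolutely continuous
spectrum has been announced for weak disorder in an interval of
energies \cite{OA}. We do not treat local eigenvalue statistics or the
values of the multifractal exponents.

Our main tool is an exact identity for the entropy of the spectral
measure (Lemma 2). It replaces the concentration estimates on which
proofs of delocalization usually rest. The idea of building $H$ by a
sequence of matrix Brownian motions is taken from \cite{SW3},
\cite{SW4}. In the limit of infinite matrices the identity reduces to
the fact that free convolution decreases convex integrals of a
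density, which goes back to Voiculescu \cite{Voi}. Eigenvalues at
$\alpha=1$ are excluded by counting resonances, in the spirit of
\cite{Lev}, \cite{AW}. In Section 4 we follow a product of two
resolvents along characteristics, as is done for band matrices in
\cite{YY}.

We recall the notions of $p$--adic analysis that we need, see
\cite{VVZ}. Let $\chi$ be the standard character of $Q_p$ and $\Omega$
the indicator of $[0,1]$. The wavelets of \cite{Koz} and their
eigenvalues are
\begin{equation}\label{wav}
\psi_{\gamma jn}(x)=p^{-\gamma/2}\chi(p^{\gamma-1}jx)
\Omega(|p^\gamma x-n|_p),\qquad
D^\alpha\psi_{\gamma jn}=\tau_\gamma\psi_{\gamma jn},\quad
\tau_\gamma=p^{\alpha(1-\gamma)}.
\end{equation}
Let $X=Q_p/Z_p$. The space $\ell^2(X)$ consists of the functions in
$L^2(Q_p)$ that are constant on unit discs, and is spanned by the
wavelets with $\gamma\ge1$. The subgroup $B_n=p^{-n}Z_p/Z_p$ has $p^n$
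points. Its cosets are the discs of level $n$. Put
$t_n=\tau_n-\tau_{n+1}$. For $x\ne y$ the kernel of the Vladimirov
operator is
\begin{equation}\label{ker}
S(x,y)=\frac{p^\alpha-1}{1-p^{-1-\alpha}}\,\frac1{|x-y|_p^{1+\alpha}}
=\sum_{n:\ x-y\in B_n}t_np^{-n}.
\end{equation}

For each disc $B$ of level $n\ge1$ let $W_B$ be a real symmetric
matrix in $\ell^2(B)$ with independent centered Gaussian elements of
variance $(1+\delta_{xy})t_np^{-n}$. Let $V$ be a real potential with
independent identically distributed values of finite variance; $V=0$
is allowed. All these objects are independent. We study the operator
\begin{equation}\label{H}
H=V+\sum_BW_B,\qquad \E\,H(x,y)^2=S(x,y)\quad(x\ne y).
\end{equation}
The $p$--adic change of variable of \cite{Koz} maps $X$ onto the
natural numbers. For $p=2$ and Gaussian $V$ it turns (\ref{H}) into
the ensemble of \cite{FOR}.

The potential and the terms with $0\notin B$ form a direct sum of
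finite matrices. The remaining series $\sum_nW_{B_n}$ almost surely
converges in norm, since $\E\|W_{B_n}\|\le C\sqrt{t_n}$. Hence $H$ is
self--adjoint. Its law is invariant under the isometries of $X$. The
translations act ergodically, because any finite family of the
independent variables is moved off itself by some translation. By
invariance it is enough to find the type of the spectral measure $\mu$
of the vector $\delta_0$.

\section{Entropy of the spectral measure}

We switch on the matrices $W_{B_n}$ one after another. Write
$W_{B_n}=p^{-n/2}{\cal B}_n(t_n)$, where ${\cal B}_n(t)$ is a Brownian
motion in symmetric matrices with variances $(1+\delta_{xy})t$. For
$\tau_{n+1}<\tau\le\tau_n$ put $N=p^n$ and define the matrix
$$
H_\tau=V+\sum_{B\subsetneq B_n}W_B+N^{-1/2}{\cal B}_n(\tau_n-\tau)
\qquad\mbox{in }\ell^2(B_n).
$$
Thus $\tau$ is the time that remains, and $1<N\tau^{1/\alpha}\le p$.
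We put $H_0=H$ and always take $\tau\le\tau_2$. For $z=\lambda+iy$,
$y>0$, let
$$
G=(H_\tau-z)^{-1},\quad g=G(0,0),\quad m=N^{-1}\tr G,\quad
u=\im g,\quad r=\im m.
$$
At $\tau=\tau_{n+1}$ the matrix only acquires new direct summands.
Therefore $G\delta_0$ is continuous in $\tau$. This includes $\tau=0$,
since $\sum_np^{-n/2}\sup_{t\le t_n}\|{\cal B}_n(t)\|<\infty$ almost
surely. We have
\begin{equation}\label{ward}
\int u\,d\lambda=\int r\,d\lambda=\pi,\qquad
|\nabla u|=|g'|\le\|G\delta_0\|^2=\frac uy .
\end{equation}
The law of $H_\tau$ is invariant under translations by $B_n$, and they
do not change $m$. So for every function $\varphi\ge0$
\begin{equation}\label{sym}
\E\,u\,\varphi(m)=\E\,r\,\varphi(m).
\end{equation}

We use three known facts. Let the diagonal elements of a real
symmetric random operator be independent of each other and of the
other elements, with densities bounded by $b$.

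{\bf A.}\quad For an $N\times N$ matrix, the probability that an
interval of length $y$ contains at least $k$ eigenvalues is at most
$(\pi bNy)^k/k!$ \cite{GV}, \cite{BHS}.

{\bf B.}\quad The expectation of each principal $2\times2$ minor of
$\im G$ is at most $(\pi b)^2$ \cite{Min}.

{\bf C.}\quad The average of the spectral measure $\mu$ of $\delta_0$
over the element $H(0,0)$ has a density bounded by $b$. If almost
surely $\int(\lambda'-\lambda)^{-2}d\mu(\lambda')<\infty$ for almost
all $\lambda$, then $\mu$ is almost surely pure point \cite{SiW}.

These facts apply to $H_\tau$ with a fixed $b$, because of the
Gaussian diagonal elements of level 1. Fact B passes to $H$ by bounded
convergence. By C, $\E\mu=\rho(\lambda)d\lambda$ with a bounded
function $\rho$, the density of states. Below $c$ and $C$ denote
positive constants that depend only on $p$, $\alpha$ and the law of
$V$.

\st{Lemma 1}{\sl Uniformly in $\tau>0$,
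\begin{align}
\E\int(u^{3/4}+r^{3/4})\,d\lambda&\le C(1+y)^{1/2},\label{low}\\
\E\int r^k\,d\lambda&\le C_k(1+y)^{1/2}\qquad(k\ge1,\ Ny\ge1).\label{high}
\end{align}
For $y\le1$ both $\E\int\frac{u^2}{1+u}d\lambda$ and
$\E\int\frac{r^2}{1+r}d\lambda$ are at least $c$.}

\pf The second moment $\E\|H_\tau\delta_0\|^2$ of the averaged
spectral measure is bounded. Hence $\bar r=\E r=\E u$ satisfies
$$
\int(1+|\lambda|)^{1/2}\,\bar r\,d\lambda\le C(1+y)^{1/2}.
$$
Since $(1+|\lambda|)^{-3/2}$ is integrable, the H\"older inequality
gives $\int\bar r^{3/4}d\lambda\le C(1+y)^{1/2}$. The Jensen
inequality then gives (\ref{low}). For $y\le1$ a fixed interval
carries half of the integral of $\bar r$. The last assertion follows
from this and the convexity of $u^2/(1+u)$.

Let $n_j$ be the number of eigenvalues in $\lambda+[jy,(j+1)y)$. Then
$r\le C(Ny)^{-1}\sum_jn_j/(1+j^2)$. By A all moments of $r$ are
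bounded when $Ny\ge1$. Now
$\E r^k\le\bar r^{3/4}(\E r^{4k-3})^{1/4}$ implies (\ref{high}).\ep

Let $F$ be one of the convex functions
$$
F_1(u)=(1+u)\log(1+u),\qquad F_2(u)=-\frac u{1+u}.
$$
Both satisfy $0\le uF''(u)\le1$. For $0<\eta\le1/2$ define
$$
Z(\tau,\eta)=\E\int F(u(\lambda+i\eta))\,d\lambda,
$$
$$
Q(\varphi)=\E\iint_{y>\eta}\varphi\,F''(u)|\nabla u|^2\,d\lambda\,dy,
\qquad
\langle\varphi\rangle=\eta\,\E\iint_{y>\eta}\varphi\,\frac{d\lambda\,dy}{y^2}.
$$
By (\ref{ward}) and the Scheff\'e lemma, $Z$ is continuous in
$\tau\ge0$. If $\varphi\ge0$ is a function of $r$ and $y$, then
(\ref{ward}) and (\ref{sym}) give
\begin{equation}\label{Q}
Q(\varphi)\le\eta^{-1}\langle\varphi r\rangle .
\end{equation}
By (\ref{ward}) and Lemma 1,
\begin{equation}\label{br}
\langle r\rangle=\pi,\quad\langle r^{3/4}\rangle\le C,\quad
\Big\langle\frac{r^2}{1+r}\Big\rangle\ge c,\quad
\langle r^k\rangle\le C_k\ \ (k\ge1,\ N\eta\ge1).
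\end{equation}

\st{Lemma 2}{\sl For $\tau_{n+1}<\tau<\tau_n$
\begin{equation}\label{id}
-\partial_\eta Z=Q(1),\qquad-\partial_\tau Z=I-Q(r),
\end{equation}
where
$$
I=\frac1{2N}\,\E\int_{y=\eta}F''(u)\Big(\frac{u^2}{\eta^2}-u_y^2\Big)d\lambda,
\qquad0\le I\le\frac\pi{2N\eta^2}.
$$}

\pf Let $t=\tau_n-\tau$. For any matrix $A$ we have
$d{\cal B}\,A\,d{\cal B}=(\tr A+A^T)\,dt$. The It\^o formula therefore
gives
\begin{equation}\label{ito}
dG=-N^{-1/2}G\,d{\cal B}\,G+(mG^2+N^{-1}G^3)\,dt.
\end{equation}
The drift of $g$ is $mg'+g''/2N$, so the drift of $u$ is
$$
{\rm Re}\,m\cdot u_\lambda+r\,u_y+\frac{u_{\lambda\lambda}}{2N}.
$$
Write $G\delta_0=v+iw$ with real $v,w$. Then $|v|^2+|w|^2=u/\eta$.
From $g'=G^2(0,0)$ we get $u_y=|v|^2-|w|^2$ and $u_\lambda=2(v,w)$.
The martingale part of $du$ is $-2N^{-1/2}(v,d{\cal B}\,w)$. Its
quadratic variation is
\begin{equation}\label{qv}
\frac4N\big(|v|^2|w|^2+(v,w)^2\big)dt=
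\frac1N\Big(\frac{u^2}{\eta^2}-u_y^2+u_\lambda^2\Big)dt.
\end{equation}

Apply the It\^o formula to $F(u)$, take the expectation and integrate
over $\lambda$. All drift terms are bounded by $u$ times a constant
depending on $\eta$, so these operations are legitimate. The terms
$F''(u)u_\lambda^2/2N$ and $F'(u)u_{\lambda\lambda}/2N$ cancel after
integration by parts. The rest of (\ref{qv}) gives $I$. Since
$\partial_\lambda{\rm Re}\,m=r_y$, the terms containing $m$ give the
expectation of
$$
\int_{y=\eta}\big(r\,\partial_yF(u)-F(u)\,r_y\big)d\lambda=
-\iint_{y>\eta}r\,\Delta F(u)\,d\lambda\,dy.
$$
This is the Green formula for the harmonic function $r$. Infinity does
not contribute, because for a finite matrix $u$ and $r$ are
$O(|z|^{-1})$ and their gradients are $O(|z|^{-2})$. Since
$\Delta F(u)=F''(u)|\nabla u|^2$, we obtain the second identity in
(\ref{id}). The Green formula with $1$ in place of $r$ gives the
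first. The bounds on $I$ follow from (\ref{ward}).\ep

Along a curve $\eta=\eta(\tau)$ with $\kappa=\eta'(\tau)$ the lemma
reads
\begin{equation}\label{curve}
-\frac{dZ}{d\tau}=I+Q(\kappa-r).
\end{equation}
For fixed $\eta$ we can integrate (\ref{id}) down to $\tau=0$. By
(\ref{Q}) and (\ref{br}) this compares $H_\tau$ with $H$:
\begin{equation}\label{comp}
|Z(\tau,\eta)-Z(0,\eta)|\le C\tau/\eta\qquad(N\eta\ge1).
\end{equation}

\section{$p$--Adic Anderson transition}

The term $I$ in (\ref{curve}) is harmless if $\eta^2\gg\tau/N$, and
the term with $\kappa$ is harmless if $\eta\ll\tau$. Both conditions
can be met exactly when $\alpha<1$.

\st{Theorem 3}{\sl For $0<\alpha<1$ the spectrum of $H$ is almost
surely purely absolutely continuous. Moreover
$d\mu=\pi^{-1}f\,d\lambda$ with $\E\int F_1(f)\,d\lambda<\infty$.}

\pf Take $F=F_1$ and
$$
\eta=\tau^\theta,\qquad\kappa=\theta\tau^{\theta-1},\qquad
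1<\theta<\frac12\Big(1+\frac1\alpha\Big).
$$
We have $\kappa-r\le-r/2+\kappa{\bf1}_{r<2\kappa}$. By (\ref{Q}) and
(\ref{br}),
$$
\kappa\,Q({\bf1}_{r<2\kappa})\le\frac\kappa\eta(2\kappa)^{1/4}
\langle r^{3/4}\rangle\le C\tau^{-1+(\theta-1)/4}.
$$
Denote by $R(\tau)\ge0$ the value of $Q(r)$ on our curve. Then
(\ref{curve}) gives, for small $\tau$,
$$
-\frac{dZ}{d\tau}+\frac12R(\tau)\le
C\tau^{1/\alpha-2\theta}+C\tau^{-1+(\theta-1)/4}.
$$
The right hand side is integrable at zero, and $Z\ge0$. Consequently
\begin{equation}\label{lim}
Z_*=\lim_{\tau\to0}Z(\tau,\tau^\theta)\ \mbox{ exists and is finite},
\qquad\int_0R(\tau)\,d\tau<\infty.
\end{equation}
The function $Z$ decreases in $\eta$, so $Z(0,\eta)\le Z_*$ for every
$\eta$.

For each realization of $H$ the integral
$\int F_1(u(\lambda+i\eta))d\lambda$ increases as $\eta\downarrow0$,
by the Jensen inequality. By monotone convergence it is almost surely
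bounded. The functions $u(\cdot+i\eta)$ are then uniformly integrable,
and their weak limit $\pi\mu$ has a density $f$. The Fatou lemma gives
$\E\int F_1(f)d\lambda\le Z_*$.\ep

In particular, an arbitrarily weak perturbation of this kind destroys
all the localized eigenfunctions (\ref{wav}).

\st{Corollary 4}{\sl Let $0<\alpha<1$, $\beta>0$, and let
$\varepsilon\ne0$ be real. Then $D^\beta+\varepsilon H$ almost surely
has purely absolutely continuous spectrum in $\ell^2(X)$.}

\pf By (\ref{wav}), $D^\beta=1-\sum_Bt'_B\Pi_B$. Here $\Pi_B$ is the
projection onto the normalized indicator $\phi_B$ of $B$, and
$t'_B\le1$ is the number $t_n$ for the exponent $\beta$ and the level
of $B$. Replace $W_B$ by $W_B-\varepsilon^{-1}t'_B\Pi_B$, and insert
the new term for $B=B_n$ at the moment $\tau=\tau_n$.

The only change in the proof of Theorem 3 is that at these moments $G$
jumps to a matrix $\tilde G$. The trace norm of $\tilde G-G$ is at most
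$|\varepsilon|^{-1}\|G\phi_B\|\,\|\tilde G\phi_B\|$. By translation
invariance and the Cauchy inequality,
$$
\E\int|\tilde u-u|\,d\lambda\le\frac\pi{|\varepsilon|N\eta}.
$$
Since $u,\tilde u\le1/\eta$, the jump of $Z$ is at most
$C\log(1/\eta)/|\varepsilon|N\eta$. These jumps are summable because
$\theta<1/\alpha$.\ep

To describe the critical point we use the entropy
$$
{\cal S}(\eta)=\frac1\pi\,\E\int F_1\big(\im(H-\lambda-i\eta)^{-1}(0,0)\big)
\,d\lambda .
$$
If a measure gives mass about $\eta^d$ to the $\eta$--neighbourhoods
of its typical points, this entropy is about $(1-d)\log(1/\eta)$. Thus
$1-{\cal S}(\eta)/\log(1/\eta)$ is the mean information dimension of
$\mu$ at the scale $\eta$.

\st{Theorem 5}{\sl For $\alpha=1$ the spectrum of $H$ is almost surely
purely singular continuous, and for all small $\eta$
\begin{equation}\label{dim}
c\log(1/\eta)\le{\cal S}(\eta)\le(1-c)\log(1/\eta).
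\end{equation}}

\pf Now $1<N\tau\le p$. We take $\eta=\kappa\tau$ with a large
constant $\kappa$, so that $N\eta\ge\kappa$.

1) {\it A lower bound in} (\ref{curve}). The positive harmonic
functions in the upper half--plane with $u(i)=1$ form a compact
family, and $|u_y(i)|\le1$ for all of them. On this family the
functional
$$
1-u_y(i)^2+\iint_{[-1,1]\times[1,2]}|\nabla u|^2
$$
is continuous. It does not vanish, since the integral is zero only for
$u\equiv1$. Hence it is at least some $c>0$. After a shift and a
dilation,
$$
(u^2-\eta^2u_y^2)(\lambda+i\eta)+
\iint_{[\lambda-\eta,\lambda+\eta]\times[\eta,2\eta]}|\nabla u|^2
\ge c\,u(\lambda+i\eta)^2 .
$$
By the Harnack inequality $F''(u)$ varies by a bounded factor on this
rectangle. Multiply by $F''(u(\lambda+i\eta))/2N\eta^2$, integrate
over $\lambda$ and take the expectation:
$$
I+\frac C{N\eta}Q(1)\ge\frac{cJ}{N\eta^2},\qquad
J=\E\int_{y=\eta}F''(u)u^2\,d\lambda .
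$$
Next, $\kappa-r\ge\kappa/2-r{\bf1}_{r>\kappa/2}$, and
$Q(r{\bf1}_{r>\kappa/2})\le4\langle r^4\rangle/\kappa^2\eta$ by
(\ref{Q}). For large $\kappa$ we have $\kappa/2\ge C/N\eta$, and
(\ref{curve}) gives
\begin{equation}\label{crit}
-\tau\frac{dZ}{d\tau}\ge\frac{cJ}{\kappa^2}-\frac C{\kappa^3},
\end{equation}
with $c$ and $C$ independent of $\kappa$.

2) {\it Proof of} (\ref{dim}). Take $F=F_1$. Then $J\ge c$ by Lemma 1,
so for a fixed large $\kappa$ the right hand side of (\ref{crit}) is
bounded below by a positive constant. In the other direction,
$(\kappa-r)_+r\le\kappa r-r^2/(1+r)$. Formulas (\ref{curve}),
(\ref{Q}) and (\ref{br}) give
$$
-\tau\frac{dZ}{d\tau}\le\frac\pi{2\kappa^2}+\pi-\frac c\kappa .
$$
For large $\kappa$ this constant is less than $\pi$. Integrating both
bounds and using (\ref{comp}) we get (\ref{dim}).

3) {\it There is no absolutely continuous part.} Take $F=F_2$. Then
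$-\pi\le Z\le0$. Since $\int_0d\tau/\tau=\infty$, the inequality
(\ref{crit}) forces $\liminf_{\tau\to0}J\le C/\kappa$. Here
$J=2\E\int u^2(1+u)^{-3}d\lambda$, and
$$
\frac u{1+u}\le\Big(\frac{u^2}{(1+u)^3}\Big)^{1/5}\big(u^{3/4}\big)^{4/5}.
$$
By the H\"older inequality and (\ref{low}), $|Z|\le CJ^{1/5}$. With
(\ref{comp}) this gives
$$
\liminf_{\eta\to0}|Z(0,\eta)|\le C\kappa^{-1/5}.
$$
As $\kappa$ is arbitrarily large, the lower limit is zero. By the
Fatou lemma, for the operator $H$ we have $u(\lambda+i0)=0$ for almost
all $\lambda$, almost surely. So $\mu$ is singular.

4) {\it There are no atoms.} In this step $G$ is the resolvent of $H$.
Let $H'$ be the restriction of $H$ to $X\setminus\{0\}$, let $G'$ be
its resolvent, and let $h=(H(x,0))_{x\ne0}$. The Gaussian vector $h$
is independent of $H'$. By the Schur complement formula,
$$
-y^{-1}\im g^{-1}=1+\|G'h\|^2 .
$$
At an atom of $\mu$ the left hand side has a finite limit as $y\to0$.
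So all atoms belong to the set
$$
{\cal A}=\{\lambda:\ \sup_{y>0}\|G'(\lambda+iy)h\|<\infty\},
$$
which does not depend on $H(0,0)$. We show that
${\bf P}(\lambda\in{\cal A})=0$ for almost every $\lambda$ with
$\rho(\lambda)>0$. Then ${\cal A}\cap\{\rho>0\}$ almost surely has
Lebesgue measure zero, and by C it has $\mu$--measure zero. Since also
$\E\mu\{\rho=0\}=0$, the theorem will follow.

Fix $\lambda$ such that $\E u(\lambda+iy)\to\pi\rho(\lambda)>0$ as
$y\to0$. Put
$$
A=\frac4{\pi\rho(\lambda)},\qquad y_n=Ap^{-n},\qquad
Y_n=p^{-n}\sum_{x\in B_n}\im G(x,x;\lambda+iy_n).
$$
Then $\E Y_n\to4/A$. By B and the inequality
$\sum_{x'}(\im G(x,x'))^2\le y_n^{-1}\im G(x,x)$ we have
$\E Y_n^2\le C+\E Y_n/A$. By the Paley--Zygmund inequality the
probability that $Y_n\ge2/A$ stays bounded away from zero. Hence with
positive probability $Y_n\ge2/A$ for infinitely many $n$. This event
is translation invariant, so it has probability one.

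The difference $G-G'$, with $G'$ extended by zero, has the kernel
$G(x,0)G(0,x')/g$. Its trace norm is $\|G\delta_0\|^2/|g|\le1/y$. The
conditional mean of $\|G'h\|^2$ given $H'$ is
$$
q(y)=\sum_{x\ne0}S(0,x)\,\|G'(\lambda+iy)\delta_x\|^2 .
$$
Each norm increases as $y\downarrow0$, and its square equals
$y^{-1}\im G'(x,x)$. By (\ref{ker}), almost surely
$$
q(0+)\ge\sum_n\frac{t_n}{y_n}\Big(Y_n-\frac1A\Big)_+
=\frac{p-1}A\sum_n\Big(Y_n-\frac1A\Big)_+=\infty .
$$
Since $h$ is Gaussian, the conditional mean of $\exp(-\|G'h\|^2)$ is
at most $(1+2q(y))^{-1/2}$. It tends to zero, so
$\lambda\notin{\cal A}$ almost surely.\ep

\st{Theorem 6}{\sl For $\alpha>1$ the spectrum of $H$ is almost surely
pure point.}

\pf Fix $\lambda$ and $0<\delta<(\alpha-1)/2$. For $n\ge2$ let $\mu_n$
be the spectral measure of $\delta_0$ at $\tau=\tau_{n+1}$, and put
$$
\Gamma_n=\int\frac{d\mu_n(\lambda')}{(\lambda'-\lambda)^2},\qquad
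N=p^n,\qquad\eta=N^{-1-\delta}.
$$
Let $\xi_n$ be the increment of $\log u(\lambda+i\eta)$ from $\tau_n$
to $\tau_{n+1}$. By (\ref{ito}) and (\ref{qv}), the drift of $\log u$
is bounded by $|m|/\eta+2/N\eta^2$, and the rate of its quadratic
variation by $2/N\eta^2$. By C, $\E|m|\le C\log(1/\eta)$. Therefore
$$
\E|\xi_n|\le C\Big(\frac{t_n}\eta\log\frac1\eta+\frac{t_n}{N\eta^2}
+\sqrt{\frac{t_n}{N\eta^2}}\,\Big),
$$
which is summable in $n$. By A and the Borel--Cantelli lemma, all
$\Gamma_n$ are finite, and for large $n$ the atoms of $\mu_n$ are at
distance at least $N^{-1-\delta/2}$ from $\lambda$. Comparing
$\Gamma_n$ and $\Gamma_{n-1}$ with $u/\eta$ we get
$\Gamma_n\le(1+N^{-\delta})e^{\xi_n}\Gamma_{n-1}$. Thus
$\int(\lambda'-\lambda)^{-2}d\mu\le\sup_n\Gamma_n<\infty$ almost
surely. The Fubini theorem and C complete the proof.\ep

\section{Wavelets and quantum diffusion}

We return to $\alpha<1$ and describe the motion of the particle. The
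averaged transition probability
$$
P_t(x,x')=\E\,|e^{-itH}(x,x')|^2
$$
depends only on $|x-x'|_p$. So $P_t$ is a radial Fourier multiplier,
like $D^\alpha$, and the wavelets are its eigenfunctions:
$$
P_t\psi_{\gamma jn}=\Lambda_\gamma(t)\psi_{\gamma jn},\qquad\gamma\ge1 .
$$
To find $\Lambda_\gamma$ we first show that the spectral densities of
the finite matrices converge strongly. We keep the notation of Theorem
3 and write $u_\tau$ to show the dependence on $\tau$.

\st{Lemma 7}{\sl If $\tau\to0$ and $\eta\to0$ with
$\eta\ge\tau^\theta$, then
$$
\E\int|u_\tau(\lambda+i\eta)-f(\lambda)|\,d\lambda\to0 .
$$}

\pf Let $F=F_1$ and $Z_0=\E\int F(f)d\lambda$. By the Jensen
inequality and the Fatou lemma, $Z(0,y)\uparrow Z_0$ as
$y\downarrow0$. We first prove that $Z_*\le Z_0$.

Fix $A>1$ and $\varepsilon>0$. For small $\tau$, (\ref{comp}) gives
$Z(\tau,A\tau)\le Z_0+C/A$. Put $w=\min(y/\tau,A)$ and take $Q$ at
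$\eta=\tau^\theta$. Integration of the first identity in (\ref{id})
gives
$$
Z(\tau,\tau^\theta)-Z(\tau,A\tau)\le\tau Q(w)\le
\frac{\tau R(\tau)}\varepsilon+\tau Q(w{\bf1}_{r<\varepsilon w}).
$$
By (\ref{Q}) and (\ref{low}) the last term is at most
$$
C\varepsilon^{1/4}\tau\int_0^\infty w^{5/4}(1+y)^{1/2}\frac{dy}{y^2}
\le C_A\varepsilon^{1/4}.
$$
By (\ref{lim}), $\liminf_{\tau\to0}\tau R(\tau)=0$. Hence
$Z_*\le Z_0+C/A+C_A\varepsilon^{1/4}$. Letting $\varepsilon\to0$ and
then $A\to\infty$ we get $Z_*\le Z_0$.

Now take a sequence $(\tau,\eta)$ as in the lemma and let
$v=u_\tau(\cdot+i\eta)$. By monotonicity in $\eta$,
$\limsup\E\int F(v)d\lambda\le Z_0$. At any fixed height the Poisson
integral of $(v+f)/2$ converges pointwise to that of $f$. The Jensen
inequality and the Fatou lemma then give
$\liminf\E\int F((v+f)/2)d\lambda\ge Z_0$. Since $F''(u)=1/(1+u)$,
$$
\E\int\frac{(v-f)^2}{8(1+v+f)}\,d\lambda\le
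\E\int\Big(\frac{F(v)+F(f)}2-F\Big(\frac{v+f}2\Big)\Big)d\lambda\to0 .
$$
The Cauchy inequality gives convergence in the mean on bounded
intervals. It extends to the whole line, because $v$ and $f$ are
nonnegative and both have integral $\pi$.\ep

\st{Theorem 8}{\sl Let $0<\alpha<1$. Uniformly for bounded $t\ge0$,
\begin{equation}\label{diff}
\lim_{\gamma\to\infty}\Lambda_\gamma(t/\tau_\gamma)=
\int e^{-2\pi\rho(\lambda)t}\rho(\lambda)\,d\lambda,
\end{equation}
where $\tau_\gamma=p^{\alpha(1-\gamma)}$ is the eigenvalue of
$D^\alpha$ on $\psi_{\gamma jn}$.}

\pf Let $\psi=p^{\gamma/2}\psi_{\gamma10}$. This is a nontrivial
character of $B_\gamma$, equal to 1 on $B_{\gamma-1}$ and extended by
zero. We also write $\psi$ for the operator of multiplication by it.
Put
$$
\Theta_\tau(z)=\sum_x\psi(x)|G(x,0)|^2=(G\psi\bar G)(0,0).
$$
Fix $s>0$ and let $\eta=s\tau_\gamma$. By the Plancherel theorem,
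\begin{equation}\label{pl}
\int_0^\infty2se^{-2st}\Lambda_\gamma(t/\tau_\gamma)\,dt=
\frac\eta\pi\int\E\,\Theta_0(\lambda+i\eta)\,d\lambda .
\end{equation}
Below $\|\cdot\|_k$ is the $L^k$ norm on the line $y=\eta$. Limits are
taken as $\gamma\to\infty$ and are uniform in $0<\tau\le\tau_\gamma$.
Note that $N\ge p^\gamma$, so $N\eta\to\infty$.

1) {\it Averages over discs.} Let
$$
M(z)=\int\frac{\rho(\lambda')\,d\lambda'}{\lambda'-z},\qquad
a(z)=p^{-\gamma}\sum_x\psi(x)\,\im G(x,x).
$$
By translation invariance Lemma 7 holds at every site $x$, with the
corresponding density $f_x$. By the ergodic theorem the average of
$f_x$ over a large disc tends to $\pi\rho$ in
$L^1(d\lambda\,d{\bf P})$. The function $\psi$ is constant on discs of
level $\gamma-1$ and has zero sum. Therefore $\E\|a\|_1\to0$ and
$\E\|r-\pi\rho\|_1\to0$. By (\ref{high}) with $k=3$ the second
convergence holds also in $L^2$. The real and imaginary parts of a
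function of the Hardy class $H^2$ have equal norms. Thus
\begin{equation}\label{av}
\E\|a\|_1\to0,\qquad\E\|m-M\|_2^2\to0 .
\end{equation}

2) {\it Characteristics.} Let $\omega(z)=z+\tau M(z)$. For real
$\lambda'$ the function $(\lambda'+i\eta-\omega(z))^{-1}$ has positive
imaginary part in $y\ge\eta$ and is asymptotic to $-1/z$. So the
integral of its imaginary part over the line $y=\eta$ is at most
$\pi$. By the Poisson formula and the Jensen inequality,
\begin{equation}\label{sub}
\|\varphi\circ\omega\|_k\le\|\varphi\|_k,\qquad k\ge1,
\end{equation}
for every Poisson integral $\varphi$ in $y>\eta$. This is the
Littlewood subordination inequality.

Since (\ref{sub}) holds on every line, the $H^2$ norm of
$M\circ\omega$ in the upper half--plane does not exceed that of $M$.
Also $M\circ\omega\to M$ pointwise as $\tau\to0$. Hence
$M\circ\omega\to M$ in $H^2$. Together with (\ref{av}), (\ref{sub})
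and (\ref{high}) this gives
\begin{equation}\label{av2}
\E\|a\circ\omega\|_1\to0,\quad\E\|m\circ\omega-M\|_2^2\to0,\quad
\E\|r\circ\omega\|_k^k\le C_k .
\end{equation}

3) {\it $\Theta$ is almost conserved.} By (\ref{ito}) the drift of
$G\psi\bar G$ at fixed $z$ is
\begin{align*}
&mG^2\psi\bar G+\bar mG\psi\bar G^2+N^{-1}\tr(G\psi\bar G)\,G\bar G\\
&\qquad+N^{-1}\big(G^3\psi\bar G+G\psi\bar G^3+G(G\psi\bar G)^T\bar G\big).
\end{align*}
If the resolvent is taken at the moving point $\omega(z)$,
$z=\lambda+i\eta$, then $m$ is replaced by $m(\omega)-M(z)$. Further,
$\tr(G\psi\bar G)=p^\gamma a/\im\omega$ and $\im\omega\ge\eta$. By
(\ref{ward}),
\begin{equation}\label{theta}
\eta^2\Big|\frac d{d\tau}\E\,\Theta_\tau(\omega)\Big|\le
2\,\E\,|m-M(z)|u+\frac{p^\gamma}N\E\,|a|u+\frac{3\,\E u}{N\eta},
\end{equation}
where $m$, $a$, $u$ (and $r$ below) are evaluated at $\omega$.

We claim that the integral of the right hand side over $\lambda$ tends
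to zero. For the last term this follows from $N\eta\to\infty$. In the
first term we replace $u$ by $r$ using (\ref{sym}), and apply the
Cauchy inequality and (\ref{av2}). In the second term $|a|$ is
invariant under translations by $B_\gamma$. So we may replace $u$ by
the average $\hat u$ of $\im G(x,x)$ over $B_\gamma$. We have
$p^\gamma\hat u/N\le r$ and $|a|\le\hat u$. Hence for any $K>0$ the
second term is at most
$$
\E|a|r\le K\,\E|a|+\E\,\hat u\,r{\bf1}_{r>K}\le K\,\E|a|+K^{-1}\E r^3 .
$$
By (\ref{av2}), and since $K$ is arbitrary, the claim follows.

Integrate (\ref{theta}) over $0<\tau\le\tau_\gamma=\eta/s$. We see
that, up to $o(1)$, we may replace $\Theta_0(z)$ in (\ref{pl}) by
$\Theta_{\tau_\gamma}(z+\tau_\gamma M(z))$.

4) {\it The limit.} At $\tau=\tau_\gamma$ the vector $G\delta_0$ is
supported in $B_{\gamma-1}$, where $\psi=1$. So by (\ref{ward})
$$
\eta\,\E\,\Theta_{\tau_\gamma}(\omega)=\eta\,\frac{\E u(\omega)}{\im\omega}
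=\frac{s\,\E r(\omega)}{s+\im M(z)} .
$$
The function $\E r(\omega)\ge0$ tends to $\pi\rho$ in $L^2$ and has
integral at most $\pi$. Hence it converges in $L^1$. We obtain, for
every $s>0$,
\begin{equation}\label{lap}
\int_0^\infty2se^{-2st}\Lambda_\gamma(t/\tau_\gamma)\,dt\to
\int\frac{s\,\rho(\lambda)}{s+\pi\rho(\lambda)}\,d\lambda .
\end{equation}

Finally,
$\Lambda_\gamma(t)=p^{-\gamma}\E\,\tr(\bar\psi e^{-itH}\psi e^{itH})$
is real and positive definite, and $\Lambda_\gamma(0)=1$. So
$\Lambda_\gamma(t/\tau_\gamma)$ is the characteristic function of a
symmetric probability measure. The right hand side of (\ref{diff}),
extended evenly, is the characteristic function of a mixture of Cauchy
laws. Formula (\ref{lap}) says that the Stieltjes transforms of the
former measures converge to that of the latter on the positive
imaginary axis. The measures therefore converge weakly, and their
characteristic functions converge uniformly on bounded sets.\ep

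Thus on wavelets of large scale, at times of order $1/\tau_\gamma$,
the averaged quantum evolution acts as
$$
\int\exp\big(-2\pi\rho(\lambda)\,t\,D^\alpha\big)\,\rho(\lambda)\,d\lambda .
$$
This is the $p$--adic diffusion with the rate $2\pi\rho(\lambda)$
given by the Fermi golden rule, averaged over the energy of the
initial state.

\end{document}
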